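\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cQ{\mathcal{Q}}
\def\bp{\mathbf{p}}
\def\by{\mathbf{y}}

\begin{document}

\title{On the non-uniqueness of the Calabi quasimorphism on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hofer-Lipschitz Calabi quasimorphisms on the Hamiltonian group of $S^2$ form an affine space of infinite dimension. In particular, the one constructed by Entov and Polterovich is not unique. In fact, new quasimorphisms appear at every scale: for any $0<a<a'<1$, there are infinitely many independent Hofer-Lipschitz quasimorphisms that vanish on the maps supported in discs of area $a$, but not on those supported in discs of area $a'$. They are obtained by adding a quasimorphism of a mapping class group to the action filtration on link Floer homology. As an application, the Hamiltonian orbit of any circle in the sphere or the disc, however small the circle, contains quasi-flats of every rank.
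\end{abstract}

\maketitle

\section{Introduction}

\subsection{Calabi quasimorphisms on $S^2$}

Let $\omega$ be an area form on $S^2$ of total area one, and let $G$ be its group of Hamiltonian diffeomorphisms, or equivalently of all diffeomorphisms preserving $\omega$. {\em Hofer's metric} on $G$ is the bi-invariant metric $d(\phi,\psi)=\|\phi\psi^{-1}\|$, where $\|\phi\|$ is the infimum of
\[ \|H\|=\int_0^1 (\max H_t-\min H_t)\,dt \]
over the Hamiltonians with $\phi^1_H=\phi$.

A real-valued function $f$ on a group is a {\em quasimorphism} if its {\em defect} $\sup|f(gh)-f(g)-f(h)|$ is finite. It is {\em homogeneous} if $f(g^n)=nf(g)$ for all $n\in\ZZ$. A homogeneous quasimorphism is invariant under conjugation and additive on commuting elements, and any quasimorphism has a {\em homogenization} $g \mapsto \lim f(g^n)/n$. Following Entov and Polterovich \cite{ep}, a {\em Calabi quasimorphism} is a homogeneous quasimorphism $\mu$ on $G$ such that
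\[ \mu(\phi^1_H)=\int_0^1\!\!\int_{S^2}H_t\,\omega\,dt \]
whenever $H$ is compactly supported in an open set that can be displaced from itself by an element of $G$. They constructed such a quasimorphism $\mu_{EP}$, and it is Lipschitz for Hofer's metric.

The subject of this paper is the corresponding uniqueness problem.

\begin{question}
\label{que:unique}
Is $\mu_{EP}$ the only Calabi quasimorphism on $G$ that is continuous for Hofer's metric?
\end{question}

The question goes back to \cite{ep}, where it is shown that any two such quasimorphisms agree on all maps generated by autonomous Hamiltonians. Thus a second one cannot be detected on the maps for which computations are usually made. Many Hofer-Lipschitz quasimorphisms on $G$ have since been built from Lagrangian links \cite{link}, see also \cite{ps1}, but the new ones recover the Calabi invariant only on discs below some area smaller than $1/2$. Buhovsky, Feuerstein, Polterovich and Shelukhin singled out a linear combination $r$ of them and asked whether it is zero \cite[Question 4.2]{bfps}. Serraille and Trifa \cite{st} proved that $r$ vanishes on the stabilizer of an equator, so that $\mu_{EP}+r$ is a candidate for a second Calabi quasimorphism.

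By an argument of Khanevsky \cite{kh1}, a second Hofer-Lipschitz Calabi quasimorphism would force the space of equators to have infinite Hofer diameter. This consequence, long a problem in its own right, was recently established by Polterovich and Shelukhin \cite{ps2}. To our knowledge Question~\ref{que:unique} itself has remained open. We answer it in the negative.

\begin{theorem}
\label{thm:main}
The Hofer-Lipschitz Calabi quasimorphisms on $G$ form an affine space of infinite dimension.
\end{theorem}

\begin{remark}
The quasimorphism $\mu_{EP}$ also satisfies a sharp one-sided form of the Lipschitz bound, often called stability or monotonicity. We do not claim this for the quasimorphisms of Theorem~\ref{thm:main}, and we do not decide whether uniqueness holds once it is imposed. Nor do we decide whether $r=0$.
\end{remark}

\subsection{Discs of arbitrary area}

A disc, by which we always mean a closed and smoothly embedded one, is displaceable exactly when its area is less than $1/2$. It turns out that this number plays no special role. For $0<a<1$, let $\cQ_a$ be the vector space of Hofer-Lipschitz homogeneous quasimorphisms on $G$ that vanish on every map supported in a disc of area at most $a$. These spaces decrease as $a$ increases. Theorem~\ref{thm:main} will follow from the case $a=1/2$ of the next result.

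\begin{theorem}
\label{thm:scales}
For all $0<a<a'<1$, the quotient $\cQ_a/\cQ_{a'}$ has infinite dimension.
\end{theorem}

The idea of varying the index with the scale follows the work of Cristofaro-Gardiner and Hind \cite{cgh} on the symplectic Banach-Mazur distance. There one takes a sequence of spectral invariants obeying a Weyl law, builds examples out of many pieces of equal size, and matches the index of the invariant to that size. Remark~\ref{rem:idea} describes the analogy.

\begin{example}
Every element of $G$ is a product of two maps supported in discs, so the intersection of all the $\cQ_a$ is zero. The situation changes as soon as the areas of the discs are bounded by some $a<1$. A nonzero element of $\cQ_a$ is bounded on the set of products of $n$ maps supported in discs of area at most $a$. Hence, for every $n$, there are elements of $G$ arbitrarily far from this set in Hofer's metric.
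\end{example}

\begin{remark}
By the criterion of Entov, Polterovich and Py \cite{epp}, a homogeneous quasimorphism on $G$ that vanishes on all small discs is $C^0$-continuous. The elements of $\cQ_a$ therefore extend to the group of area and orientation preserving homeomorphisms.
\end{remark}

\subsection{Mapping class groups}

Our quasimorphisms come from surface topology. Let $D_1,\ldots,D_k\subset S^2$ be pairwise disjoint discs of the same area $\lambda$, and let $\Gamma_k$ be the mapping class group of the sphere with $k$ marked points. If $\phi\in G$ preserves $D_1\cup\dots\cup D_k$, then collapsing each disc to a point gives a class $[\phi]\in\Gamma_k$.

\begin{theorem}
\label{thm:extend}
Let $k\ge4$ and $\lambda>1/(k+1)$. For every homogeneous quasimorphism $q$ on $\Gamma_k$, there is a Hofer-Lipschitz homogeneous quasimorphism $Q$ on $G$ such that $Q(\phi)=q([\phi])$ for all $\phi$ preserving $D_1\cup\dots\cup D_k$.
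\end{theorem}

\begin{remark}
\label{rem:sharp}
The number $1/(k+1)$ cannot be lowered. We show in Proposition~\ref{prop:small} that for smaller discs no nonzero $q$ has such an extension.
\end{remark}

The closest earlier result is due to Morabito \cite{mor}. For maps of the disc preserving $k$ circles, with areas in the same range, he bounded the Hofer norm from below by the linking number of the associated braid. Chen \cite{chen} showed that this braid does not change under Hofer-small perturbations; for periodic orbits, see Alves and Meiwes \cite{am}. The idea of passing from quasimorphisms of braid groups to quasimorphisms of $G$ is due to Gambaudo and Ghys \cite{gg}. Their construction is by averaging, and its results are in general not Hofer continuous \cite{kh3}.

\subsection{The Lagrangian Hofer distance}

Let $L$ be an embedded circle in a surface, and let $\mathcal{L}(L)$ be its orbit under compactly supported Hamiltonian diffeomorphisms. The distance between two circles in $\mathcal{L}(L)$ is the infimum of $\|\psi\|$ over the $\psi$ taking one to the other. A {\em quasi-flat of rank $n$} in a metric space is a quasi-isometric embedding of $\RR^n$.

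\begin{theorem}
\label{thm:circles}
Let $L$ be any embedded circle in $S^2$, or in the interior of a disc. Then $\mathcal{L}(L)$ contains quasi-flats of every rank.
\end{theorem}

For an equator this recovers the infinite diameter theorem of \cite{ps2}, which our proof does not use. Every other circle in $S^2$ is displaceable, so its own Floer homology vanishes. The finiteness of the total area matters, since the orbit of a circle in $\RR^2$ is bounded \cite{usher}. For earlier results on diameters of the disc and on unions of several circles, see \cite{kh1,trifa}.

\section{Proofs}

\subsection{Floer homology in the symmetric product}
\label{sec:floer}

We first describe the Floer theory that we need. It is the link Floer homology of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{link}, presented as the Floer homology of a monotone torus.

Fix $k\ge 4$ and pairwise disjoint discs $D_1,\ldots,D_k$ of area $\lambda$, with
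\[ \frac1{k+1}<\lambda<\frac1k, \qquad\text{and set}\qquad \eta=\frac{(k+1)\lambda-1}{2k-2}>0. \]
Let $X$ be the $k$-th symmetric product of $S^2$. With its natural complex structure $J_X$ it is $\CC P^k$. The diagonal $\Delta\subset X$, consisting of the configurations with a repeated point, is an irreducible hypersurface of degree $2k-2$. On $X^\circ=X\setminus\Delta$ the sum of the area forms of the factors is a K\"ahler form $\omega_X$. Let
\[ T=\partial D_1\times\dots\times\partial D_k\ \subset\ P=D_1\times\dots\times D_k, \]
regarded as subsets of $X^\circ$. Then $T$ is a Lagrangian torus and $P$ is contractible.

Let $V$ be an open neighborhood of $\Delta$ with $\overline V\cap P=\emptyset$. By \cite[\S7]{perutz}, there is a K\"ahler form $\omega_V$ on $X$ that equals $\omega_X$ outside $V$ and gives a line area one.

We add to $\omega_V$ a form dual to $\Delta$. Let $s$ be a section of $\mathcal{O}(2k-2)$ defining $\Delta$, let $\theta>0$ be the Chern form of the standard metric on this bundle, and let $\rho=\log|s|^2$. Choose $R$ with $\{\rho\le -R\}\subset V$, and a smooth convex function $\chi$ which is constant near $-\infty$ and is the identity on $[-R,\infty)$. The Chern form of the metric $e^{-\chi(\rho)}|\cdot|^2$ is
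\[ \tau=(1-\chi'(\rho))\,\theta+\chi''(\rho)\,\tfrac{i}{2\pi}\,\partial\rho\wedge\bar\partial\rho\ \ge\ 0. \]
It is supported in $V$. Since $s$ has unit length outside $V$ in the new metric, $\int u^*\tau=u\cdot\Delta$ for every map $u$ of a compact oriented surface whose boundary avoids $V$. We equip $X$ with the K\"ahler form
\[ \Omega=\omega_V+\eta\,\tau . \]
The group $H_2(X,T)$ is generated by the $k$ coordinate discs in $P$ and a line. The discs have area $\lambda$ and Maslov index $2$. The line has area $1+\eta(2k-2)=(k+1)\lambda$ and Maslov index $2(k+1)$. So $T$ is monotone in $(X,\Omega)$.

Let $A_*$ be the Lagrangian quantum homology of $T$ over $\CC[z,z^{-1}]$, where $\deg z=-2$. Its product has degree $-k$ and unit $e\in A_k$. We use two published facts.
\begin{itemize}
\item With the standard spin structure, the disc potential of $T$, which counts holomorphic discs of Maslov index $2$, is $W=\zeta_1+\dots+\zeta_k+(\zeta_1\cdots\zeta_k)^{-1}$; see \cite[\S\S4--5]{link}.
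\item If the disc potential of a monotone torus has a nondegenerate critical point at $(1,\ldots,1)$, then its quantum homology at $z=1$ is, as a $\ZZ/2$-graded algebra, the Clifford algebra of the Hessian there; see \cite{cho,bc} and \cite[\S4]{sheridan}.
\end{itemize}
Here $(1,\ldots,1)$ is critical, and the Hessian $(\delta_{ij}+1)$ has determinant $k+1$. In the Clifford algebra of a nondegenerate form, every nonzero even or odd element generates the whole algebra as a two-sided ideal. Hence, for every nonzero $\alpha\in A_0$, there are homogeneous classes $\beta_i,\beta_i'$ with
\begin{equation}
\label{eqn:simple}
e=\sum_i\beta_i\,\alpha\,\beta_i',\qquad \deg\beta_i+\deg\beta_i'=3k.
\end{equation}

Next we recall the Floer complex, for which we refer to \cite{lz,zap}. Let $\cH$ be the set of smooth functions on $[0,1]\times X$ that vanish on $[0,1]\times V$. Their flows fix $\overline V$ pointwise. They form a group, with product and inverse
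\[ (K\#K')_t=K_t+K'_t\circ(\phi_K^t)^{-1},\qquad \overline K_t=-K_t\circ\phi^t_K. \]
A {\em chord} of $K\in\cH$ is a flow line $x:[0,1]\to X$ with both ends on $T$. Chords avoid $\overline V$. We call $K$ {\em nondegenerate} if $\phi^1_K(T)$ is transverse to $T$; such $K$ are $C^\infty$-dense in $\cH$. A {\em capped chord} $\hat x$ is a chord together with a half-disc $w$ contracting it into $T$, where cappings of equal area are identified. Its action is
\[ \cA_K(\hat x)=\int_0^1K_t(x(t))\,dt-\int w^*\Omega. \]

For nondegenerate $K$, the capped chords are a basis over $\CC$ of a complex $CF_*(K)$, which has finite dimension in each degree. Attaching a disc of Maslov index $2$ lowers the degree by $2$ and the action by $\lambda$. If $K$ is the usual extension of a small Morse function on $T$, the chords are the critical points, and with the constant capping their degrees are the Morse indices. The homology of $CF_*(K)$ is canonically identified with $A_*$. Under this identification, continuation maps induce the identity, and the triangle product $CF(K)\otimes CF(K')\to CF(K\#K')$ induces the product of $A_*$.

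The differential, the continuation maps and the product all count solutions
\[ u:(S,\partial S)\to(X,T),\qquad (du-X_{\cK})^{0,1}=0. \]
Here $S$ is a disc with two or three boundary punctures, $\cK$ is a one-form on $S$ with values in functions on $X$, and the $\Omega$-compatible almost complex structure $J$ may depend on the point of $S$. We call $(\cK,J)$ {\em admissible} if $\cK=0$ and $J=J_X$ on $V$.

As in \cite{link}, we use only admissible data. This does not interfere with transversality. Indeed, every solution, and every holomorphic disc with boundary on $T$, maps a neighborhood of the boundary of its domain into $X\setminus\overline V$, where the data can be perturbed freely. A nonconstant holomorphic sphere has Chern number at least $k+1\ge5$, so sphere bubbles are excluded by the index.

Let $E(u)=\frac12\int|du-X_\cK|^2$ be the energy, and let $\delta>0$. For the continuation map from $K$ to $K'$ we use a small admissible perturbation of the linear homotopy. The energy identity then shows that a solution from $\hat x$ to $\hat y$ satisfies
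\begin{equation}
\label{eqn:cont}
\cA_{K'}(\hat y)\le\cA_K(\hat x)+\int_0^1\max(K'_t-K_t)\,dt+\delta-E(u).
\end{equation}
For the product, choose $(t_1,t_2):S\to[0,1]^2$, locally constant on $\partial S$ and equal to $(t,1)$, $(0,t)$ and $(t,t)$ on the three strip-like ends. The form
\[ \cK=K_{t_1}\,dt_1+K'_{t_2}\circ(\phi_K^{t_1})^{-1}\,dt_2 \]
vanishes on $V$ and has zero curvature. After a small admissible perturbation, a solution with inputs $\hat x,\hat x'$ and output $\hat y$ therefore satisfies
\begin{equation}
\label{eqn:prod}
\cA_{K\#K'}(\hat y)\le\cA_K(\hat x)+\cA_{K'}(\hat x')+\delta-E(u).
\end{equation}
The term $E(u)$ is usually discarded at this point. We will use it to pay for changes of braid type.

\subsection{Braids and the diagonal}
\label{sec:braids}

Choose a point $p_i$ in the interior of each $D_i$, and take $\bp=\{p_1,\ldots,p_k\}\in P$ as the set of marked points for $\Gamma_k$. A loop in $X^\circ$ based at $\bp$ is traced by an isotopy of $S^2$ starting at the identity, and the end of this isotopy defines an element of $\Gamma_k$. A path $x$ in $X^\circ$ with ends in $P$ can be closed up to such a loop inside the contractible set $P$. In this way it determines a class $b(x)\in\Gamma_k$, which we call its {\em braid}. The braid is locally constant in $x$, and following $x'$ and then $x$ gives $b(x)b(x')$.

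Since $\Delta$ is irreducible, its smooth locus is connected, and so all positive meridians of $\Delta$ are conjugate. Let $\sigma\in\Gamma_k$ be the braid of one of them; it is a half twist.

\begin{lemma}
\label{lem:cost}
Let $u$ be a solution for admissible data, with output $y$ and with input $x$, or inputs $x,x'$. Then $N=u\cdot\Delta$ satisfies
\[ 0\le\eta N\le E(u). \]
Moreover, $b(y)$ is the product of $b(x)$, respectively $b(x)b(x')$, with $N$ conjugates of $\sigma^{\pm1}$.
\end{lemma}

\begin{proof}
On $u^{-1}(V)$ the map $u$ is $J_X$-holomorphic. The set $u^{-1}(\Delta)$ is compact and misses $\partial S$, because $T$ and the chords avoid $\overline V$. By the identity theorem its accumulation points form an open and closed subset of $S$, so there are none. Thus $u^{-1}(\Delta)$ is finite, and each of its points contributes positively to $N$. Since $\omega_V$ is K\"ahler and $\tau$ is supported in $V$,
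\[ E(u)\ge\int_{u^{-1}(V)}u^*\Omega\ge\eta\int_S u^*\tau=\eta N. \]

Around each point of $u^{-1}(\Delta)$ take a small disc, mapped into $V$ and into an affine chart. Translate the restriction of $u$ to this disc by a small generic vector. By Sard's theorem, the translate misses the singular locus of $\Delta$ and is transverse to the smooth locus. It is holomorphic, so the number of its intersections with $\Delta$ is the local intersection number. The translation does not change the free homotopy class of the boundary circle in $X^\circ$.

Now compactify $S$ to a closed disc by adding the chords. By the previous paragraph, the boundary loop of this disc is a product of $N$ conjugates of a meridian in $\pi_1(X^\circ)$. This loop consists of the chords together with arcs in $T\subset P$, which gives the second assertion.
\end{proof}

We will also need the braids that come from $G$. Let $\phi\in G$, and let $\by\in P$ satisfy $\phi(\by)\in P$. Let $D_i'\supset D_i$ be slightly larger disjoint discs. Choose diffeomorphisms $h_0,h_1$, supported in the interior of $\bigcup D_i'$, with $h_0(\bp)=\by$ and $h_1(\bp)=\phi(\by)$. For any isotopy $\phi^t$ from the identity to $\phi$, the path $t\mapsto\phi^t(\by)$ has braid
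\begin{equation}
\label{eqn:braid}
b(\phi,\by)=\text{the class of } h_1^{-1}\phi\, h_0 .
\end{equation}
We set
\[ \cB(\phi)=\{\,b(\phi,\by)\ |\ \by\in T,\ \phi(\by)\in T\,\}\subset\Gamma_k. \]

\subsection{Change of filtration}
\label{sec:filtration}

We now come to the main construction.

\begin{remark}
\label{rem:idea}
({\em Outline.}) In \cite{cgh}, domains are assembled from many balls of equal size, and the index of an ECH capacity is chosen so that it registers these balls and ignores all smaller ones. The link spectral invariants also obey a Weyl law \cite{link}, and the $k$-th one measures area in units of $1/(k+1)$. We fill most of the sphere with $k$ discs slightly larger than this unit. For a map preserving the discs, the invariant ignores everything that happens in the small region between them, except for the way in which the discs are braided. By letting $k$ grow we can distinguish any two areas $a<a'$, through the number of discs that they accommodate.

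The main ingredient is a way of reading off the braid. By Lemma~\ref{lem:cost}, each elementary change of braid costs energy at least $\eta$. We can therefore add a small quasimorphism of the braid to the action without losing the usual estimates.
\end{remark}

Let $q$ be a homogeneous quasimorphism on $\Gamma_k$ with defect $D$, and assume in this subsection that
\begin{equation}
\label{eqn:small}
D+|q(\sigma)|\le\eta.
\end{equation}
Multiplication by a conjugate of $\sigma^{\pm1}$ then changes $q$ by at most $\eta$. So Lemma~\ref{lem:cost} gives
\begin{equation}
\label{eqn:pay}
\begin{aligned}
q(b(y))&\le q(b(x))+E(u) &&\text{for strips,}\\
q(b(y))&\le q(b(x))+q(b(x'))+D+E(u) &&\text{for triangles.}
\end{aligned}
\end{equation}
Define the {\em level} of a capped chord to be
\[ \ell^q(\hat x)=\cA_K(\hat x)+q(b(x)), \]
and the level of a nonzero chain to be the largest level of a generator occurring in it. For nondegenerate $K$ and a nonzero homogeneous class $\alpha\in A_*$, let $c^q(\alpha,K)$ be the least level of a homogeneous cycle in $CF_*(K)$ representing $\alpha$. The case $q=0$ gives the usual spectral invariant $c^0$.

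\begin{lemma}
\label{lem:props}
The number $c^q(\alpha,K)$ does not depend on $J$, and it extends to all $K\in\cH$ so that the following hold.
\begin{enumerate}
\item $\int_0^1\min(K'_t-K_t)\,dt\le c^q(\alpha,K')-c^q(\alpha,K)\le\int_0^1\max(K'_t-K_t)\,dt$.
\item If $\alpha\beta\ne0$, then $c^q(\alpha\beta,K\#K')\le c^q(\alpha,K)+c^q(\beta,K')+D$.
\item If $q(b(x))=v$ for every chord $x$ of $K$, then $c^q(\alpha,K)=c^0(\alpha,K)+v$.
\item $c^q(\alpha,0)\le\frac\lambda2\deg\alpha$.
\item If $K=K'$ near $\{(t,\phi^t_K(\by))\ |\ t\in[0,1],\ \by\in T\}$, then $c^q(\alpha,K)=c^q(\alpha,K')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add \eqref{eqn:cont} to the first line of \eqref{eqn:pay}. The energy cancels, so the continuation map raises levels by at most $\int\max(K'_t-K_t)\,dt+\delta$. Letting $\delta\to0$, and exchanging $K$ and $K'$, proves (1) in the nondegenerate case. Taking $K=K'$ shows independence of $J$, and (1) gives the extension to $\cH$ by continuity.

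In the same way, \eqref{eqn:prod} and the second line of \eqref{eqn:pay} prove (2) when $K$, $K'$ and $K\#K'$ are nondegenerate. Such pairs are $C^\infty$-dense, so (2) holds in general.

Item (3) is clear for nondegenerate $K$. In general, let $K_i\to K$ in $C^\infty$, with $K_i$ nondegenerate. Any sequence of chords of the $K_i$ has a subsequence converging to a chord of $K$. Since braids are locally constant, $K_i$ satisfies the hypothesis of (3) for large $i$, and we pass to the limit.

For (4), approximate $0$ by extensions of small Morse functions on $T$. The chords are constant, so their braids are trivial. A generator of degree $\deg\alpha$ over a critical point of index $i\ge0$ has action close to $\frac\lambda2(\deg\alpha-i)$.

For (5), by adding the same small function to $K$ and $K'$ we may assume that $K$ is nondegenerate. The Hamiltonians $(1-s)K+sK'$ then all have the same capped chords, with the same degrees and levels. So $c^q(\alpha,(1-s)K+sK')$ is a continuous function of $s$ with values in a finite set, and it is constant.
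\end{proof}

Write $c^q(K)=c^q(e,K)$. The next lemma adapts the duality argument of Entov and Polterovich \cite{ep}; for Lagrangian versions of that argument see \cite{lz,ks}.

\begin{lemma}
\label{lem:qm}
For all $K,K'\in\cH$,
\[ |c^q(K\#K')-c^q(K)-c^q(K')|\le 3D+2. \]
\end{lemma}

\begin{proof}
We claim that
\begin{equation}
\label{eqn:inverse}
c^q(K)+c^q(\overline K)\le 2D+2
\end{equation}
for all $K$. Given this, Lemma~\ref{lem:props}(2) applied to $K=(K\#K')\#\overline{K'}$ yields
\[ c^q(K)\le c^q(K\#K')+c^q(\overline{K'})+D\le c^q(K\#K')-c^q(K')+3D+2. \]
The bound in the other direction is Lemma~\ref{lem:props}(2) itself.

To prove \eqref{eqn:inverse} we may assume that $K$ is nondegenerate. We first check that Floer-theoretic Poincar\'e duality reverses levels. Write $\phi^t=\phi_K^t$ and
\[ g^r_t=(\phi^{rt})^{-1}\,\phi^r\,(\phi^{r(1-t)})^{-1},\qquad r,t\in[0,1]. \]
This is a contraction of the loop $g^1_t$ through loops based at the identity. Its generating Hamiltonians, in both parameters, vanish on $V$. The substitution
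\[ u(s,t)\mapsto g^1_t(u(-s,1-t)) \]
takes the Floer strips of $(K,J_t)$ to those of $(\overline K,(g^1_t)_*J_{1-t})$, with the two ends exchanged, and the new data are admissible. Transporting cappings along the contraction, we obtain the standard identification of $CF_{k-*}(\overline K)$ with the dual of $CF_*(K)$. It takes generators to dual generators, up to sign, and it changes the sign of the action. Since the $g^r_t$ preserve $X^\circ$, it replaces each braid by its inverse. As $q$ is homogeneous, it therefore changes the sign of $\ell^q$.

Let $c=c^q(K)$, and let $Z\in CF_k(K)$ be a cycle representing $e$. By the definition of $c$, this cycle is not in the span of the boundaries and the generators of level less than $c$. Choose a linear functional on $CF_k(K)$ that vanishes on this span but not on $Z$. It is a cocycle which is not a coboundary, and it involves only generators of level at least $c$. By duality, it defines a nonzero class $\alpha\in A_0$ with $c^q(\alpha,\overline K)\le -c$.

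Now apply \eqref{eqn:simple}, discarding any terms that are zero. The level of a sum is at most the largest level of a summand. So items (2) and (4) of Lemma~\ref{lem:props} give
\begin{align*}
c^q(\overline K)&\le\max_i\big(c^q(\beta_i,0)+c^q(\alpha,\overline K)+c^q(\beta'_i,0)\big)+2D\\
&\le -c+\tfrac32k\lambda+2D.
\end{align*}
Since $k\lambda<1$, this proves \eqref{eqn:inverse}.
\end{proof}

Note that the constant in Lemma~\ref{lem:qm} does not depend on $V$.

\subsection{Proof of Theorem~\ref{thm:extend}}

For the applications we need the following more precise statement.

\begin{proposition}
\label{prop:key}
Let $q$ be a homogeneous quasimorphism on $\Gamma_k$. There is a Hofer-Lipschitz homogeneous quasimorphism $Q$ on $G$ with the following property: if $\phi\in G$ and $v\in\RR$ are such that $q=nv$ on $\cB(\phi^n)$ for all $n\ge1$, then $Q(\phi)=v$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:extend}, assuming Proposition~\ref{prop:key}]
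If $\phi$ preserves the union of the discs, then it preserves $P$. Since $P$ is connected, $b(\phi,\by)$ is the same for all $\by\in P$, and taking $\by=\bp$ shows that it is $[\phi]$. Thus $\cB(\phi^n)=\{[\phi]^n\}$, and the proposition applies with $v=q([\phi])$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We may multiply $q$ by a small positive constant and divide $Q$ by it afterwards, so we assume \eqref{eqn:small}.

For large integers $j$, carry out the construction above with $V=V_j=\{\rho<-j\}$, and call the resulting invariants $c^q_j$ and $c^0_j$. Choose smooth functions $\kappa_j:X\to[0,1]$ that vanish on $V_j$ and equal one outside $V_{j-1}$. Let $\mathcal{P}$ be the group, under $\#$, of Hamiltonians $H$ on $S^2$ such that each $H_t$ has mean zero. For $H\in\mathcal{P}$ set
\[ H^{(j)}_t(\by)=\kappa_j(\by)\sum_{y\in\by}H_t(y),\qquad f_j(H)=c^q_j(H^{(j)})-c^0_j(H^{(j)}). \]
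On any given compact subset of $X^\circ$, the flow of $H^{(j)}$ is induced by $\phi^t_H$ once $j$ is large. We record three properties of $f_j$.

First, $k\min H_t\le H^{(j)}_t\le k\max H_t$, since $\min H_t\le0\le\max H_t$. Also $c^q_j(0)=c^0_j(0)$ by Lemma~\ref{lem:props}(3). Hence Lemma~\ref{lem:props}(1) gives
\begin{equation}
\label{eqn:f1}
|f_j(H)|\le k\|H\|.
\end{equation}

Second, fix $H,H'\in\mathcal{P}$. The functions $(H\#H')^{(j)}$ and $H^{(j)}\#H'^{(j)}$ agree on any given compact subset of $[0,1]\times X^\circ$ once $j$ is large. By Lemma~\ref{lem:props}(5), they then have the same invariants. Applying Lemma~\ref{lem:qm} to $q$ and to $0$, we get for large $j$
\begin{equation}
\label{eqn:f2}
|f_j(H\#H')-f_j(H)-f_j(H')|\le3D+4.
\end{equation}

Third, for large $j$ the braids of the chords of $H^{(j)}$ form the set $\cB(\phi^1_H)$. By Lemma~\ref{lem:props}(3), for large $j$,
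\begin{equation}
\label{eqn:f3}
f_j(H)=v\quad\text{if } q=v \text{ on } \cB(\phi^1_H).
\end{equation}

Let $f(H)$ be the limit of the bounded sequence $f_j(H)$ along a fixed nonprincipal ultrafilter. Then $f$ satisfies \eqref{eqn:f1}, \eqref{eqn:f2} and \eqref{eqn:f3}. In particular, it is a quasimorphism on $\mathcal{P}$. Let $\bar f$ be its homogenization.

By \eqref{eqn:f3}, $f$ vanishes on the kernel of the surjection $\mathcal{P}\to G$, $H\mapsto\phi^1_H$, and hence so does $\bar f$. If $H$ and $H'$ have the same image in $G$, then their $n$-th powers differ by an element of this kernel. So $n|\bar f(H)-\bar f(H')|$ is bounded in $n$, and $\bar f(H)=\bar f(H')$. Therefore $\bar f$ descends to a homogeneous quasimorphism $Q$ on $G$. The required property of $Q$ follows by applying \eqref{eqn:f3} to the powers of a Hamiltonian generating $\phi$.

Finally, $\|H\#H'\|\le\|H\|+\|H'\|$, so \eqref{eqn:f1} gives $|Q(\phi)|\le k\|\phi\|$. By bi-invariance, $d(\phi^n,\psi^n)\le n\,d(\phi,\psi)$. Writing $D_Q$ for the defect of $Q$, we obtain
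\[ n|Q(\phi)-Q(\psi)|\le|Q(\phi^n\psi^{-n})|+D_Q\le kn\,d(\phi,\psi)+D_Q. \]
Dividing by $n$ and letting $n\to\infty$ shows that $Q$ is Lipschitz.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and \ref{thm:scales}}
\label{sec:scales}

A mapping class is {\em pure} if it fixes each marked point. A circle in the complement of the marked points is {\em essential} if it has at least two of them on each side. We use two known facts.
\begin{itemize}
\item[(A)] For $l\ge5$, there is an infinite dimensional space $\mathcal{R}_l$ of homogeneous quasimorphisms on $\Gamma_l$ that vanish on every class preserving an essential circle.
\item[(B)] Every pure class is a product of Dehn twists \cite{fm}. The twist about a given circle is represented by an element of $G$ supported in an arbitrarily thin annulus around that circle.
\end{itemize}
Fact (A) is due to Bestvina and Fujiwara \cite{bf}. From the action on the curve graph, with base vertex $x_0$, they construct infinitely many quasimorphisms $h$, linearly independent modulo bounded functions, which satisfy $|h(\gamma)|\le \operatorname{dist}(x_0,\gamma x_0)$. The homogenizations therefore vanish on every element with a bounded orbit. Since pure classes form a subgroup of finite index, a nonzero element of $\mathcal{R}_l$ is nonzero on some pure class.

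\begin{proof}[Proof of Theorem~\ref{thm:scales}]
We begin by choosing the scale. Take integers $k$ and $m$ with
\[ 4\le m<k,\qquad a<\frac m{k+1}<a'. \]
Then take $\lambda\in(\frac1{k+1},\frac1k)$ so close to $\frac1{k+1}$ that
\[ m\lambda<a',\qquad (k-m+1)\lambda<1-a. \]
Fix disjoint discs $D_1,\ldots,D_k$ of area $\lambda$. By joining some of them with arcs and thickening slightly, we obtain:
\begin{itemize}
\item a disc $U$ of area less than $a'$, which contains $D_1,\ldots,D_m$ in its interior and misses the other $D_i$;
\item a disc $U'$ of area less than $1-a$, which contains $D_m,\ldots,D_k$ in its interior and misses the other $D_i$.
\end{itemize}

Next we choose $q$. Let $q'\in\mathcal{R}_{m+1}$. For a pure class $\gamma\in\Gamma_k$ and a set $I$ of $m+1$ marked points, let $\gamma_I$ be the class obtained by forgetting the other points. It is an element of $\Gamma_{m+1}$ up to conjugacy, so $q'(\gamma_I)$ is well defined. We claim that there is a homogeneous quasimorphism $q$ on $\Gamma_k$ with
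\begin{equation}
\label{eqn:transfer}
q(\gamma)=\sum_{|I|=m+1}q'(\gamma_I)\qquad\text{for all pure }\gamma.
\end{equation}
This is the usual transfer construction. Let $I_0=\{p_1,\ldots,p_{m+1}\}$, and let $g_i$ be coset representatives for the pure subgroup. For $\gamma\in\Gamma_k$ write $\gamma g_i=g_{\gamma(i)}n_i(\gamma)$ with $n_i(\gamma)$ pure. Then $n_i(\gamma\gamma')=n_{\gamma'(i)}(\gamma)\,n_i(\gamma')$, so $\gamma\mapsto\sum_iq'(n_i(\gamma)_{I_0})$ is a quasimorphism. On pure classes it equals $(m+1)!\,(k-m-1)!$ times the sum in \eqref{eqn:transfer}. We divide by this constant and homogenize.

We will use the following observation twice.
\begin{itemize}
\item[$(*)$] If a representative of the pure class $\gamma$ is the identity on a disc with at least two points of $I$ in its interior, then $q'(\gamma_I)=0$.
\end{itemize}
Indeed, such a disc contains a circle surrounding exactly two points of $I$. This circle is essential for $I$, and it is preserved.

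Let $Q$ be given by Proposition~\ref{prop:key} applied to $q$. We show that $Q\in\cQ_a$. Let $\phi$ be supported in a disc of area at most $a$. The group $G$ acts transitively on discs of a given area, and the complement of $U'$ has area greater than $a$. So after conjugating we may assume that $\phi$ is the identity on $U'$.

Let $n\ge1$, and let $\by\in T$ satisfy $\phi^n(\by)\in T$. The configurations $\by$ and $\phi^n(\by)$ have the same points in $U'$. In \eqref{eqn:braid} we can therefore take $h_0$ and $h_1$ to preserve $U'$ and to agree on it. Then $b(\phi^n,\by)$ has a representative that is the identity on $U'$, and so does its $k!$-th power, which is pure. Only $m-1$ marked points lie outside $U'$, so every $I$ has at least two points inside. By \eqref{eqn:transfer} and $(*)$, we get $q(b(\phi^n,\by))=0$. Hence $q=0$ on $\cB(\phi^n)$ for all $n\ge1$, and $Q(\phi)=0$.

We now evaluate $Q$ on maps supported in $U$. Let $\gamma'$ be any pure class for the marked points $I_0$. The complement of $U$ contains just one point of $I_0$. So every circle in $S^2\setminus I_0$ is isotopic to one in the interior of $U\setminus(D_1\cup\dots\cup D_m)$. By (B), $\gamma'$ is represented by some $\phi\in G$ that is supported in $U$ and is the identity on all the $D_i$.

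Consider the sum \eqref{eqn:transfer} for $[\phi]$. By $(*)$, applied to the closure of $S^2\setminus U$, only the $k-m$ sets $I=\{p_1,\ldots,p_m,p_j\}$ with $j>m$ contribute. Each contributes $q'(\gamma')$, because $p_j$ can be moved to $p_{m+1}$ by a diffeomorphism supported outside $U$. As in the proof of Theorem~\ref{thm:extend}, we conclude that
\begin{equation}
\label{eqn:value}
Q(\phi)=q([\phi])=(k-m)\,q'(\gamma').
\end{equation}

To finish, let $q'_1,q'_2,\ldots\in\mathcal{R}_{m+1}$ be linearly independent, and let $Q_1,Q_2,\ldots\in\cQ_a$ be the resulting quasimorphisms. If a finite combination $\sum t_iQ_i$ lies in $\cQ_{a'}$, then it vanishes on all maps supported in $U$. By \eqref{eqn:value}, $\sum t_iq_i'$ then vanishes on all pure classes, so every $t_i$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:scales}, the space $\cQ_{1/2}$ has infinite dimension. So it is enough to show that $\mu_{EP}+Q$ is a Calabi quasimorphism for each $Q\in\cQ_{1/2}$. This amounts to showing that $Q(\phi^1_H)=0$ whenever $H$ is compactly supported in a displaceable open set.

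Such an $H$ is supported in the interior of a displaceable compact subsurface with smooth boundary. Then $\phi_H^1$ is a product of commuting maps, one supported in each component. Since $Q$ is additive on commuting elements, it suffices to show that each component $Y$ lies in a disc of area less than $1/2$.

Let $h\in G$ displace $Y$. Let $F$ be the complement of the component of $S^2\setminus Y$ that contains $h(Y)$. Let $F'$ be the complement of the component of $S^2\setminus h(Y)$ that contains $Y$. These are discs, containing $Y$ and $h(Y)$ respectively. They are disjoint, because $F$ is connected, contains $Y$ and misses $h(Y)$. So one of $F$ and $h^{-1}(F')$ has area less than $1/2$, and both contain $Y$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:circles}}

Here we match the scale to the circle, and then follow the argument of Khanevsky \cite{kh1}.

\begin{proof}
Suppose first that $L\subset S^2$, and let $a$ and $1-a$ be the areas of its two sides. Since $0<a<1$, there are arbitrarily large $k$ for which $a(k+1)$ is not an integer. Choose such a $k\ge5$, large enough that $m=\lfloor a(k+1)\rfloor$ satisfies $2\le m\le k-2$. Then
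\[ \frac m{k+1}<a,\qquad\frac{k-m}{k+1}<1-a. \]
So for some $\lambda>1/(k+1)$ there are $k$ disjoint discs of area $\lambda$ in $S^2\setminus L$, with $m$ on one side of $L$ and $k-m$ on the other. In particular, $L$ is essential.

Fix $n$. By (A) and linear algebra, there are $q_1,\ldots,q_n\in\mathcal{R}_k$ and pure classes $\gamma_1,\ldots,\gamma_n$ with $q_i(\gamma_j)=\delta_{ij}$. By (B), we have $\gamma_j=[\phi_j]$ for some $\phi_j\in G$ equal to the identity on the discs. Let $Q_i$ be given by Proposition~\ref{prop:key} applied to $q_i$, so that $Q_i(\phi_j)=\delta_{ij}$.

If $\phi(L)=L$, then every class in $\cB(\phi)$ preserves $L$, because in \eqref{eqn:braid} we can take $h_0$ and $h_1$ supported away from $L$. The same holds for the powers of $\phi$. Therefore each $Q_i$ vanishes on the stabilizer of $L$.

For $v\in\ZZ^n$ put $\Phi_v=\phi_1^{v_1}\cdots\phi_n^{v_n}$. By bi-invariance, the distance between $\Phi_v(L)$ and $\Phi_w(L)$ is at most $\sum_j|v_j-w_j|\,\|\phi_j\|$. For the lower bound, suppose that $\psi(\Phi_v(L))=\Phi_w(L)$. Then $\Phi_w^{-1}\psi\Phi_v$ stabilizes $L$, so $Q_i$ vanishes on it. Expanding this product of $2n+1$ factors gives
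\[ |v_i-w_i|\le|Q_i(\psi)|+2nD_{Q_i}\le C\|\psi\|+C, \]
where $C$ is independent of $v$, $w$ and $\psi$. Thus $v\mapsto\Phi_v(L)$ is a quasi-isometric embedding of $\ZZ^n$. Rounding coordinates gives one of $\RR^n$.

If $L$ lies in the interior of a disc, we rescale the area and identify this interior with $S^2\setminus\{\infty\}$. Choose the discs $D_i$, and the annuli supporting the twists, to miss $\infty$. The $\phi_j$ are then compactly supported Hamiltonian diffeomorphisms of the open disc, so the upper bound holds as before. The lower bound also holds, since extending a map to $S^2$ does not increase its Hofer norm.
\end{proof}

\subsection{Discs below the threshold}

It remains to justify Remark~\ref{rem:sharp}. Once there is room for an additional disc, braids no longer bound Hofer's norm from below on the large scale. The use of a spare disc is a familiar device in Hofer geometry; compare \cite{kh2}.

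\begin{proposition}
\label{prop:small}
Let $k\ge4$, and let $D_1,\ldots,D_k$ be disjoint discs of area $\lambda<1/(k+1)$. There is a constant $C$ such that every pure class in $\Gamma_k$ equals $[\phi]$ for some $\phi\in G$ that preserves each $D_i$ and has $\|\phi\|\le C$. Consequently, the conclusion of Theorem~\ref{thm:extend} fails for every $q\ne0$.
\end{proposition}

\begin{proof}
Choose a further disc $D_0$ of area $\lambda$, disjoint from the others, and mark a point $p_0$ in it. For each $i\ge1$ fix $s_i\in G$ that exchanges $D_0$ and $D_i$ and preserves the remaining discs.

Suppose that $\gamma\in\Gamma_k$ pushes the point $p_i$ around a loop. We may assume that the loop misses $p_0$, so that it also defines a point push in $\Gamma_{k+1}$. By (B), the latter is represented by some $g\in G$ equal to the identity on all $k+1$ discs. Then $s_ig^{-1}s_i^{-1}$ represents a push of $p_0$, which becomes trivial when $p_0$ is forgotten. Hence
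\[ \phi=g\,s_i\,g^{-1}s_i^{-1} \]
preserves each disc and has class $\gamma$ in $\Gamma_k$. By conjugation invariance, $\|\phi\|\le2\|s_i\|$.

By induction on the Birman exact sequence \cite{fm}, every pure class in $\Gamma_k$ is a product of at most $k-3$ point pushes. So we can take $C=2k\max_i\|s_i\|$. If $q$ had an extension as in Theorem~\ref{thm:extend}, it would be bounded on pure classes, and hence zero.
\end{proof}

\end{document}
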